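\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cL}{\mathcal L}
\newcommand{\cO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fo}{\mathfrak o}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\val}{\operatorname{val}}

\title{Quantum unique ergodicity over $\mathbb Q_p$ without Hecke operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove quantum unique ergodicity for all vectors in the principal series on the quotients of $\PGL_2(\Q_p)$ attached to maximal quaternion orders, with no Hecke assumption. On every compact quotient, arithmetic or not, we show that the principal series has bounded multiplicities and that every open set carries a definite share of the mass. Equidistribution and the mass bound both fail over a quadratic extension of $\Q_p$.
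\end{abstract}

\maketitle

\section{Introduction}

The quantum unique ergodicity conjecture of Rudnick and Sarnak~\cite{RS} predicts that the mass of high-frequency Laplace eigenfunctions on a compact hyperbolic surface equidistributes. Lindenstrauss~\cite{Li} proved it on congruence surfaces, for those eigenfunctions which are also Hecke eigenfunctions. For arbitrary surfaces and eigenfunctions, Dyatlov and Jin~\cite{DJ} bounded the mass of each open set from below, using the fractal uncertainty principle of Bourgain and Dyatlov~\cite{BD}. It is well known that the Hecke assumption could be dropped if eigenvalue multiplicities were bounded; see~\cite{Sa} for this problem. To our knowledge it remains open, and the classical estimate of B\'erard~\cite{Be} saves only a logarithm over the trivial bound.

Answering a question of Cohen~\cite{Co}, Badalucco and Franchi~\cite{BF} recently proved a fractal uncertainty principle over $\Q_p$; they report an independent proof by Shi. Call a subset of $\Z/p^s\Z$ \emph{$L$-porous} if, for $0\le j\le s-L$, each class modulo $p^j$ contains a class modulo $p^{j+L}$ which misses it. Let $\mathcal F_s$ be the unitary Fourier transform on $\Z/p^s\Z$.

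\begin{thm}[Badalucco--Franchi]\label{thm:fup}
There are $C,\beta>0$, depending only on $p$ and $L$, such that $\|\one_Y\mathcal F_s\one_X\|\le Cp^{-\beta s}$ for all $L$-porous $X,Y\subset\Z/p^s\Z$.
\end{thm}

The decisive step in their proof is algebraic. Following Osgood, Siripuram and Wu~\cite{OSW}, a Fourier minor is shown to be non-zero by a divisibility argument at $p$. We show here that this kind of unique continuation gives more for eigenfunctions than its Archimedean counterpart is known to give: it bounds their multiplicities, and so removes the Hecke assumption.

We first fix the setting. Let $G=\PGL_2(\Q_p)$, acting on $\PP^1(\Q_p)$ by M\"obius maps, and let $K=\PGL_2(\Z_p)$. A \emph{lattice} is a discrete cocompact subgroup $\Gamma\subset G$. We give $Z=\Gamma\backslash G$ its invariant probability measure $dz$, and let $G$ act on functions by $(g\phi)(z)=\phi(zg)$. For a unitary character $\chi$ of $\Q_p^\times$, the \emph{principal series} $\pi_\chi$ is the irreducible representation of $G$ on $L^2(\Q_p)$ given by
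\begin{equation}\label{eq:model}
(\pi_\chi(g^{-1})f)(x)=\chi(g'(x))\,|g'(x)|^{1/2}f(gx).
\end{equation}
Let $N=N(\chi)$ be the least positive integer such that $\chi^2$ is trivial on $1+p^N\Z_p$. The number $p^N$ plays the role of the frequency. The role of an eigenspace is played by $L^2(Z)_\chi$, the sum of all copies of $\pi_\chi$ in $L^2(Z)$. We write $\mult_\Gamma(\chi)$ for the number of copies in an orthogonal decomposition.

An \emph{embedding} is an isometric intertwining map $\iota:L^2(\Q_p)\to L^2(Z)_\chi$. Put
$$
v_r=p^{r/2}\one_{p^r\Z_p},\qquad N_1=\lceil N/2\rceil,\qquad v=v_{N_1},\qquad \mu_\iota=|\iota v|^2\,dz .
$$
For $N\ge2$, the function $\iota v$ is a microlocal lift in the sense of Nelson~\cite[Definition~21]{Ne}.

Now let $R$ be a maximal order in a definite quaternion algebra over $\Q$ which splits at $p$. The image $\Gamma_R$ of $R[1/p]^\times$ in $G$ is a lattice. Its Hecke operators $T_\ell$, $\ell\ne p$, commute with $G$, and each $L^2(Z)_\chi$ is an orthogonal sum of copies of $\pi_\chi$ on which they act by scalars. Call an embedding onto such a copy a \emph{Hecke embedding}. The $p$-adic form of Lindenstrauss's theorem is \cite[Theorem~27]{Ne}.

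\begin{thm}[Nelson]\label{thm:nelson}
Let $\Gamma=\Gamma_R$. If $N(\chi_j)\to\infty$ and $\iota_j$ is a Hecke embedding of $\pi_{\chi_j}$, then $\mu_{\iota_j}\to dz$ weakly.
\end{thm}

Nelson deduces that Hecke newvectors in the principal series equidistribute. He notes in \cite[Remark~9]{Ne} that an unproved multiplicity hypothesis would make the Hecke condition automatic. Our main result needs no such hypothesis, and it applies to every vector.

\begin{thm}[Quantum unique ergodicity over $\Q_p$]\label{thm:que}
Let $\Gamma=\Gamma_R$. If $N(\chi_j)\to\infty$ and $\phi_j$ is any unit vector in $L^2(Z)_{\chi_j}$, then $|\phi_j|^2\,dz\to dz$ weakly.
\end{thm}

The proof goes through the following bound, which uses no arithmetic. The trivial bound is $O_\Gamma(p^N)$.

\begin{thm}[Bounded multiplicities]\label{thm:mult}
For every lattice $\Gamma\subset G$, the numbers $\mult_\Gamma(\chi)$ are bounded independently of $\chi$. If $\Gamma$ is torsion free, then
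$$
\mult_\Gamma(\chi)\le p^2(p+1)^2\,|\Gamma\backslash G/K| .
$$
\end{thm}

For congruence lattices, boundedness can also be read off from the spectral halo theorem of Liu, Wan and Xiao~\cite{LWX} on the slopes of $U_p$, although we have not seen that theorem applied to equidistribution. We take from their paper the use of Mahler coefficients and the divisibility statement in Lemma~\ref{lem:mahler}. They prove that this divisibility is sharp using Atkin--Lehner theory and forms of higher weight. We instead compute the leading terms and appeal to Hermite interpolation, which gives a short direct proof for all lattices.

Lattices in $G$ move in continuous families, so most of them are not arithmetic. We do not prove equidistribution for those. We do obtain the $p$-adic form of the Dyatlov--Jin theorem, and this is where Theorem~\ref{thm:fup} itself is used.

\begin{thm}[Lower bound on mass]\label{thm:mass}
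Let $\Gamma\subset G$ be any lattice and let $\Omega\subset Z$ be open and non-empty. There are $c>0$ and $N_0$ such that
$$
\int_\Omega|\phi|^2\,dz\ge c\int_Z|\phi|^2\,dz
$$
whenever $N(\chi)\ge N_0$ and $\phi\in L^2(Z)_\chi$.
\end{thm}

These theorems depend on the field being $\Q_p$. Let $F$ be its unramified quadratic extension, and define the principal series of $\PGL_2(F)$ and the integer $N$ in the same way.

\begin{thm}[Failure over a quadratic extension]\label{thm:scar}
Let $\Gamma\subset\PGL_2(F)$ be a lattice such that $\Gamma\cap G$ is a lattice in $G$. There are a compact null set $S\subset\Gamma\backslash\PGL_2(F)$ and unit vectors $\phi_j$, each generating a principal series, with $N\to\infty$, such that every neighbourhood of $S$ contains the support of $\phi_j$ for all large $j$.
\end{thm}

Congruence examples are obtained by extending the scalars of $R$ to a real quadratic field in which $p$ is inert. The obstruction corresponds to the pair of orthogonal lines that defeats fractal uncertainty in dimension two~\cite{Co2}, and resembles Kelmer's scars for cat maps~\cite{Ke}. The construction is a Poincar\'e series, as in~\cite{KK}, of a relatively cuspidal representation in the sense of~\cite{KT}.

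Here is an outline of the proof of Theorem~\ref{thm:mult}. Copies of $\pi_\chi$ give eigenfunctions of a transfer operator whose entries are cyclotomic integers, and we regard these entries as $p$-adic numbers. After rescaling and reducing to the residue field, the eigenvalue equation says that the Mahler coefficients of an eigenfunction vanish above some index, while a certain transform of them vanishes below almost the same index. An uncertainty principle over the residue field leaves only a bounded number of free coefficients.

\section{Reduction to the multiplicity bound}

In this section we reduce questions about arbitrary vectors to the measures $\mu_\iota$, and deduce Theorem~\ref{thm:que} from Theorem~\ref{thm:mult}. Write $\pi=\pi_\chi$, let $K(m)\subset K$ be the principal congruence subgroup of level $p^m$, and put
$$
u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix},\qquad
\bar u(y)=\begin{pmatrix}1&0\\y&1\end{pmatrix},\qquad
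a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix}.
$$
Thus $a(y)u(x)=u(xy)a(y)$ and $a(y)\bar u(x)=\bar u(x/y)a(y)$. Let $e(\cdot)$ be the standard additive character of $\Q_p$, with kernel $\Z_p$, and set $w_{r,\eta}(x)=e(\eta x)v_r(x)$.

Assume $N\ge2$. The map $y\mapsto\chi^2(1+y)$ is additive on $p^{N_1}\Z_p$, so it equals $e(\Lambda y)$ there, with $|\Lambda|=p^N$. By \eqref{eq:model}, $\pi(u(y))$ is translation by $y$, and
\begin{equation}\label{eq:action}
\pi(a(y))v_r=\chi(y)^{-1}v_{r+\val y},\qquad
\pi(\bar u(b))v_r=w_{r,\Lambda b}\quad\text{if }|b|\le p^{r-N_1}.
\end{equation}

\begin{lem}\label{lem:packets}
Let $m\ge1$ and $N\ge4m$. Let $A$ be a bounded operator on $L^2(\Q_p)$ which commutes with $\pi(K(m))$.
\begin{enumerate}
\item The vectors $v_r$, $m\le r\le N-2m$, are eigenvectors of $A$, all with the same eigenvalue.
\item The vectors $\pi(k)v$ and $\pi(ka(y)\bar u(1))v$, where $k\in K$ and $0<|y|<1$, are eigenvectors of $A$. They span a dense subspace.
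\end{enumerate}
\end{lem}

\begin{proof}
We claim that $w_{r,\eta}$ is an eigenvector whenever $r\ge m$ and $|\eta|\ge p^{r+m}$. Since $A$ commutes with translations by $p^r\Z_p$, it preserves the space of functions with Fourier support in the ball $\eta+p^{-r}\Z_p$. It also commutes with dilations by the group $1+\eta^{-1}p^{-r}\Z_p\subset1+p^m\Z_p$, which acts transitively on this ball. The only functions in the space fixed by these dilations are the multiples of $w_{r,\eta}$. This proves the claim.

For (1), take $|b|=p^{r+m-N}$. Then $\bar u(b)\in K(m)$, and $\pi(\bar u(b))v_r=w_{r,\Lambda b}$ is covered by the claim. So $v_r$ is an eigenvector of $A$, and likewise of $A^*$. No two of the $v_r$ are orthogonal, so the eigenvalues agree.

For (2), note that $v$ is an eigenvector by (1). If $|y|=p^{-j}<1$, then $a(y)\bar u(1)=\bar u(1/y)a(y)$, so $\pi(a(y)\bar u(1))v$ is a multiple of $w_{N_1+j,\Lambda/y}$, which is covered by the claim. As $K(m)$ is normal in $K$, the same conclusions hold for $\pi(k)^{-1}A\pi(k)$. Hence all the listed vectors are eigenvectors.

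Their closed span is $K$-invariant. It contains $w_{N_1,\eta}$ for $|\eta|\le p^N$, and $w_{N_1+j,\eta}$ for $|\eta|=p^{N+j}$, together with their translates by $\Z_p$. It therefore contains $e(\eta x)\one_{\Z_p}$ for every $\eta$, and hence all of $L^2(\Z_p)$. Since $K$ is transitive on $\PP^1(\Q_p)$, it is the whole space.
\end{proof}

If $f$ is a $K(m)$-invariant function on $Z$ and $N\ge 4m$, the lemma applies to $A=\iota^*f\iota$ and gives
\begin{equation}\label{eq:indep}
\int_Zf\,|\iota v_r|^2\,dz=\mu_\iota(f)\qquad(m\le r\le N-2m).
\end{equation}
By \eqref{eq:action}, the measure $\mu_\iota$ is invariant under $a(\Z_p^\times)$. By \eqref{eq:action} and \eqref{eq:indep},
\begin{equation}\label{eq:inv}
\mu_\iota(a(y)f)=\mu_\iota(f)\quad\text{once $N$ is large in terms of $m$ and $y$.}
\end{equation}

Let $G^+$ be the image of $\operatorname{SL}_2(\Q_p)$ in $G$. The quotient $G/G^+$ is a finite abelian group of exponent two, and $G=G^+a(\Q_p^\times)$. We use the Howe--Moore theorem~\cite{HM}: if a unitary representation of $G$ has no non-zero $G^+$-fixed vector, then its matrix coefficients vanish at infinity.

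\begin{prop}\label{prop:all}
Let $\Gamma$ be any lattice, let $f:Z\to\mathbb R$ be locally constant, and let $\varepsilon>0$. There are a finite set $\Sigma\subset G$ and an integer $N_0$ such that, for $N(\chi)\ge N_0$, every unit vector $\phi\in L^2(Z)_\chi$ satisfies
$$
\int_Zf|\phi|^2\,dz\ \ge\ \min\Big\{\int_Zf\,dz-\varepsilon,\ \inf_{\iota}\min_{g\in\Sigma}\mu_\iota(g^{-1}f)\Big\},
$$
where $\iota$ runs over the embeddings of $\pi_\chi$.
\end{prop}

\begin{proof}
Choose $m$ such that $f$ is $K(m)$-invariant. Let $P$ be the orthogonal projection onto $L^2(Z)_\chi$, and decompose this space by embeddings $\iota_1,\dots,\iota_d$. Lemma~\ref{lem:packets} applies to each block $\iota_i^*f\iota_j$. So, for each vector $w$ listed in part (2), the self-adjoint operator $PfP$ preserves the span of $\iota_1w,\dots,\iota_dw$. It therefore has a complete system of eigenvectors of the form $\iota w$, with $\iota$ an embedding. The eigenvalues are of the form $\mu_\iota(g^{-1}f)$, where $g=k$ or $g=ka(y)\bar u(1)$.

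When $g$ stays in a compact set, only finitely many functions $g^{-1}f$ occur. It thus suffices to show that, for $g=ka(y)\bar u(1)$,
$$
\mu_\iota(g^{-1}f)\longrightarrow\int_Zf\,dz\qquad\text{as }y\to0,
$$
uniformly in $k$, $\iota$ and $\chi$ with $N(\chi)\ge N_0$. Since $f$ has finitely many $K$-translates, we may take $k=1$.

Write $f$ as the sum of its mean, a combination of non-trivial characters $\theta$ of $G/\Gamma G^+$, and a $K(m)$-invariant function $f_0$ orthogonal to all $G^+$-invariant functions. Each $\theta$ is non-trivial on some $a(y_0)$. So \eqref{eq:inv} gives $\mu_\iota(\theta)=0$ for large $N$, and then $\mu_\iota(g^{-1}\theta)=0$ for all $g$.

For $f_0$ we use Margulis's thickening argument. By invariance under $a(\Z_p^\times)$, we have $\mu_\iota(g^{-1}f_0)=\mu_\iota(f_y)$, where $f_y(z)$ is the average of $f_0(za(s)\bar u(-1)a(1/y))$ over $s\in\Z_p^\times$. Inserting $a(s')u(x)$ in front of $a(1/y)$, with $s'\in1+p^m\Z_p$ and $x\in p^m\Z_p$, does not change this value. Hence $f_y(z)$ is the Haar average of $f_0(zha(1/y))$ over the compact open set of elements
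$$
h=a(s)\bar u(-1)a(s')u(x)=\bar u(-1/s)\,a(ss')\,u(x).
$$
In other words $f_y(z)=\langle a(1/y)f_0,\kappa_z\rangle$, where $\kappa_z$ is the density of the image of this average under $h\mapsto zh$. The function $\kappa_z$ depends on $z$ in a locally constant way, so only finitely many of them occur. By Howe--Moore, $f_y\to0$ uniformly on $Z$.
\end{proof}

\begin{prop}
Theorem~\ref{thm:mult} implies Theorem~\ref{thm:que}.
\end{prop}

\begin{proof}
Let $M=\sup_\chi\mult_\Gamma(\chi)$. Consider any sequence of embeddings with $N\to\infty$ such that $\mu_\iota$ has a weak limit $\mu$. Each $\iota$ is a sum $\sum c_i\iota_i$ of at most $M$ orthogonal Hecke embeddings, with $\sum|c_i|^2=1$. By Cauchy--Schwarz, $|\iota v|^2\le\sum_i|\iota_iv|^2$. Theorem~\ref{thm:nelson} then gives $\mu\le M\,dz$.

By \eqref{eq:inv}, the bounded density of $\mu$ is invariant under $a(\Q_p^\times)$. By Howe--Moore it is also $G^+$-invariant, and so it is constant. Hence $\mu=dz$.

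It follows that, for each locally constant $f$, we have $\mu_\iota(f)\to\int f\,dz$ as $N\to\infty$, uniformly in $\iota$. Proposition~\ref{prop:all}, applied to $f$ and to $-f$, now gives $\int f|\phi_j|^2\,dz\to\int f\,dz$. Such functions $f$ are dense in $C(Z,\mathbb R)$.
\end{proof}

\section{Proof of Theorem \ref{thm:mult}}

A lattice is finitely generated, so by Selberg's lemma it has a torsion-free subgroup of finite index. Passing to such a subgroup can only increase multiplicities. We therefore assume that $\Gamma$ is torsion free, so that it acts freely on $G/K$.

\subsection{A transfer operator}

Let $J\subset K$ be the subgroup of index $p^2(p+1)$ whose elements can be written as $h=\left(\begin{smallmatrix}*&*\\p^3c&1\end{smallmatrix}\right)$ with entries in $\Z_p$. Such an $h$ is an isometry of $\Z_p$. With $d=\det h\in\Z_p^\times$, we have
\begin{equation}\label{eq:h}
h(x)=h(0)+\frac{d\,x}{1+p^3cx},\qquad h'(x)=\frac d{(1+p^3cx)^2}.
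\end{equation}
Choose representatives $g_1,\dots,g_t$ for $\Gamma\backslash G/J$. Thus $t=p^2(p+1)|\Gamma\backslash G/K|$, and our aim is to prove that $\mult_\Gamma(\chi)\le(p+1)t$.

For $0\le b<p$, let $\alpha_b=u(b)a(p)$, which is the map $x\mapsto b+px$. For each pair $(i,b)$ there are a unique index $j$ and a unique $h_{ib}\in J$ with $g_i\alpha_bh_{ib}\in\Gamma g_j$. We write $(i,b)\to j$, and denote the parameters of $h_{ib}$ by $c_{ib}$ and $d_{ib}$.

\begin{lem}\label{lem:distinct}
For fixed $j$, the numbers $c_{ib}$ with $(i,b)\to j$ are distinct modulo $p$.
\end{lem}

\begin{proof}
Suppose that $g_i\alpha_bh_{ib}=\gamma g_j$ and $g_{i'}\alpha_{b'}h_{i'b'}=\gamma'g_j$, with $\gamma,\gamma'\in\Gamma$ and $c_{ib}\equiv c_{i'b'}\pmod p$. The lower left entry of $h_{ib}h_{i'b'}^{-1}$ is then divisible by $p^4$, so conjugation by $a(p)$ keeps this element in $J$. Hence
$$
g_i^{-1}\gamma\gamma'^{-1}g_{i'}=u(b)\,a(p)h_{ib}h_{i'b'}^{-1}a(p)^{-1}\,u(-b')\in J.
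$$
Thus $i=i'$, and $\gamma=\gamma'$ because the action is free. Now $\alpha_bh_{ib}=\alpha_{b'}h_{ib'}$, and comparing the images of $\Z_p$ gives $b=b'$.
\end{proof}

For a tuple $f=(f_1,\dots,f_t)$ of locally constant functions on $\Z_p$, define
\begin{equation}\label{eq:L}
(\cL f)_j(x)=\sum_{(i,b)\to j}\chi(d_{ib})\,\chi^{-2}(1+p^3c_{ib}x)\,f_i\big(b+p\,h_{ib}(x)\big).
\end{equation}
Let $N'=\max(N-3,0)$, and let $V$ be the space of tuples which are constant on classes modulo $p^{N'}$. The operator $\cL$ preserves $V$. For $r>N'$, it sends tuples that are constant modulo $p^r$ to tuples that are constant modulo $p^{r-1}$.

\begin{lem}\label{lem:transfer}
Let $\lambda=p^{1/2}\chi(p)^{-1}$. Then $\mult_\Gamma(\chi)\le\dim\ker(\cL|_V-\lambda)$.
\end{lem}

\begin{proof}
Extend functions on $\Z_p$ by zero. For an intertwining map $\iota:L^2(\Q_p)\to L^2(Z)$, the functions $\iota f_i$ are locally constant, so we may set $\ell(f)=\sum_i(\iota f_i)(\Gamma g_i)$. If $\ell=0$, then every $\iota f_i$ vanishes on $\bigcup_l\Gamma g_lJ=G$, since $\pi(J)$ preserves the functions supported in $\Z_p$. By irreducibility $\iota=0$. So $\iota\mapsto\ell$ is injective.

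Let $f_{ib}=f_i\one_{b+p\Z_p}$. If $(i,b)\to j$, then
$$
(\iota f_{ib})(\Gamma g_i)=\big(\iota\,\pi(\alpha_bh_{ib})^{-1}f_{ib}\big)(\Gamma g_j).
$$
By \eqref{eq:model} and \eqref{eq:h}, the function $\pi(\alpha_bh_{ib})^{-1}f_{ib}$ is $\lambda^{-1}$ times the corresponding term of \eqref{eq:L}. Summing over $(i,b)$ gives $\ell\circ\cL=\lambda\ell$. Every tuple is carried into $V$ by a power of $\cL$, so $\ell$ is determined by its restriction to $V$. This restriction lies in the $\lambda$-eigenspace of the transpose of $\cL|_V$, which has the stated dimension.
\end{proof}

If $N\le4$, then $\dim V\le pt$ and we are done. From now on we assume $N\ge5$.

\subsection{Mahler coefficients}

We may suppose that $\lambda$ is an eigenvalue of $\cL|_V$. Then $\lambda$ and the roots of unity $\chi(\Z_p^\times)$ generate a number field, which we embed in a finite extension $E$ of $\Q_p$. This does not change the dimension in Lemma~\ref{lem:transfer}. From now on all functions are $E$-valued, and \eqref{eq:L} defines a bounded operator on tuples of continuous functions.

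Let $\cO$ be the ring of integers of $E$, and put
$$
\zeta=\chi^{-2}(\exp p^3),\qquad\varpi=\zeta-1.
$$
The root of unity $\zeta$ has order $p^{N-3}\ge p^2$, so $p\in\varpi^2\cO$.

Recall that a continuous function on $\Z_p$ has a uniformly convergent Mahler expansion $f(x)=\sum_{m\ge0}\Delta_m[f]\binom xm$. An integer-valued polynomial of degree $k$ has integral Mahler coefficients, and these vanish for $m>k$. For $n\ge0$ we write $n=n_0+pn_1$ with $0\le n_0<p$.

\begin{lem}\label{lem:mahler}
Let $h\in J$ have parameters $c$ and $d$, and let $0\le b<p$. For all $m,n\ge0$, the number
$$
\varpi^{n_1-m}\,\Delta_m\Big[\chi^{-2}(1+p^3cx)\binom{b+p\,h(x)}n\Big]
$$
lies in $\cO$. It is congruent modulo $\varpi$ to $\binom b{n_0}d^{\,n_1}\binom m{n_1}c^{\,m-n_1}$, which is read as zero if $m<n_1$.
\end{lem}

\begin{proof}
Work in $\cO[[Y]]$, with the ideal $\fa=(\varpi,Y^p)$. The function in brackets is the coefficient of $Y^n$ in
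$$
\Psi(x)=\zeta^{\vartheta(x)}(1+Y)^{b+p\,h(x)},\qquad\vartheta(x)=p^{-3}\log(1+p^3cx).
$$
Expand $\vartheta(x)=\sum\vartheta_rx^r$ and $h(x)=\sum h_rx^r$. We have $\vartheta_0=0$, $\vartheta_1=c$ and $h_1=d$. For $r\ge2$, both $\vartheta_r$ and $h_r$ are divisible by $p^r$, because $3(r-1)-\val r\ge r$. Therefore
$$
\Psi(x)=\prod_{r\ge0}q_r^{\,x^r},\qquad q_0=(1+Y)^{b+ph_0},\qquad q_r=\zeta^{\vartheta_r}(1+Y)^{ph_r}\quad(r\ge1).
$$
Since $p\in\fa^2$, we have $(1+Y)^p\equiv1+Y^p\pmod{\fa^2}$. Moreover, taking $p$-th powers maps $1+\fa^s$ into $1+\fa^{s+1}$ for $s\ge1$. It follows that
$$
q_0\equiv(1+Y)^b\ \ (\mathrm{mod}\ \fa),\qquad
q_1-1\equiv c\varpi+dY^p\ \ (\mathrm{mod}\ \fa^2),\qquad
q_r-1\in\fa^{r+1}\quad(r\ge2).
$$

Let $\mathcal C$ be the set of continuous $\cO[[Y]]$-valued functions whose $m$-th Mahler coefficient lies in $\fa^m$ for all $m$. Define $\mathcal C'$ in the same way with $\fa^{m+1}$. Since $\binom xk\binom xl$ is integer-valued of degree $k+l$, the set $\mathcal C$ is a ring and $\mathcal C'$ is an ideal in it. Both are closed under uniform $\fa$-adic limits.

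The function $q_1^x=\sum_m(q_1-1)^m\binom xm$ lies in $\mathcal C$. For $r\ge2$, the function
$$
q_r^{\,x^r}-1=\sum_{k\ge1}(q_r-1)^k\binom{x^r}k
$$
lies in $\mathcal C'$, because its $k$-th term has degree $rk$ and its coefficient lies in $\fa^{rk+1}$. Hence $\Psi-q_0q_1^x\in\mathcal C'$, and so
$$
\Delta_m[\Psi]\equiv(1+Y)^b(c\varpi+dY^p)^m\pmod{\fa^{m+1}}.
$$
In any element of $\fa^{m+1}$, the coefficient of $Y^n$ lies in $\varpi^{m+1-n_1}\cO$. As $b<p$, the coefficient of $Y^n$ on the right is $\binom b{n_0}\binom m{n_1}d^{n_1}(c\varpi)^{m-n_1}$. The lemma follows.
\end{proof}

To a tuple $f\in V$ we attach the rescaled coefficients
$$
x_{in}=\varpi^{-n_1}\Delta_n[f_i]\qquad(1\le i\le t,\ n\ge0).
$$
Each $f_i$ is a linear combination of functions $x\mapsto\zeta^{sx}$, whose Mahler coefficients $(\zeta^s-1)^n$ lie in $\varpi^n\cO$. Hence $x_{in}\to0$ as $n\to\infty$. Lemma~\ref{lem:mahler} shows that $\Delta_m[(\cL f)_j]=\varpi^m(Mx)_{jm}$, where $M$ is an infinite matrix over $\cO$ satisfying
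\begin{equation}\label{eq:M}
M_{jm,in}\equiv\sum_{b:\,(i,b)\to j}\chi(d_{ib})\,d_{ib}^{\,n_1}\binom b{n_0}\binom m{n_1}c_{ib}^{\,m-n_1}\pmod\varpi.
\end{equation}
The equation $\cL f=\lambda f$ therefore reads
\begin{equation}\label{eq:eigen}
\lambda\,x_{jm}=\varpi^{\,m-\lfloor m/p\rfloor}(Mx)_{jm}\qquad\text{for all }j,m.
\end{equation}

\subsection{An uncertainty principle over the residue field}

Let $\mathbb F$ be the residue field of $E$, and let $\overline M$ be the reduction of $M$. The next lemma plays the part that universal sampling sets play in~\cite{BF}.

\begin{lem}\label{lem:hermite}
Let $k\ge0$, and let $(y_{in})$ be a sequence in $\mathbb F$ with $y_{in}=0$ for $n\ge pk$. If $(\overline My)_{jm}=0$ for all $j$ and all $m<pk$, then $y=0$.
\end{lem}

\begin{proof}
For $0\le r<k$, put
$$
y(i,b,r)=\chi(d_{ib})\,d_{ib}^{\,r}\sum_{n_0=0}^{p-1}\binom b{n_0}y_{i,n_0+pr}\in\mathbb F .
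$$
For a polynomial $Q\in\mathbb F[X]$, let $D_{c,r}Q$ be the coefficient of $(X-c)^r$ in $Q$. Thus $D_{c,r}X^m=\binom mrc^{m-r}$. By \eqref{eq:M}, the hypothesis says that, for each $j$,
$$
\sum_{(i,b)\to j}\ \sum_{r<k}y(i,b,r)\,D_{c_{ib},r}Q=0\qquad\text{whenever }\deg Q<pk.
$$
By Lemma~\ref{lem:distinct}, the points $c_{ib}$ in this sum are distinct elements of $\mathbb F_p$, so there are at most $p$ of them. By the Chinese remainder theorem, a polynomial of degree less than $pk$ can be prescribed freely modulo each $(X-c_{ib})^k$. Hence every $y(i,b,r)$ vanishes. The matrix $\big(\binom b{n_0}\big)_{0\le b,n_0<p}$ is triangular with unit diagonal, so $y=0$.
\end{proof}

\subsection{Completion of the proof}

Let $W$ be the space of sequences $x$ attached to the elements of $\ker(\cL|_V-\lambda)$. The sequences in $W$ with all entries in $\cO$ form an $\cO$-lattice in $W$. Their reductions form an $\mathbb F$-space $\overline W$ of the same dimension as $W$.Define $\sigma$ by $|\lambda|_E=|\varpi|_E^\sigma$, and let $k\ge0$ be the least integer with $\sigma\le(p-1)(k+1)$. The function $m-\lfloor m/p\rfloor$ is non-decreasing. It is less than $\sigma$ for $0\le m<pk$, and greater than $\sigma$ for $m>p(k+1)$. By \eqref{eq:eigen}, every $y\in\overline W$ therefore satisfies
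$$
(\overline My)_{jm}=0\quad\text{for }m<pk,\qquad\qquad y_{jm}=0\quad\text{for }m>p(k+1).
$$
If also $y_{jm}=0$ for all $j$ and all $pk\le m\le p(k+1)$, then $y=0$ by Lemma~\ref{lem:hermite}. So an element of $\overline W$ is determined by these $(p+1)t$ coordinates. Together with Lemma~\ref{lem:transfer}, this gives $\mult_\Gamma(\chi)\le(p+1)t$. Theorem~\ref{thm:mult} follows, and with it Theorem~\ref{thm:que}.\qed

\section{Proof of Theorem \ref{thm:mass}}

We first treat the measures $\mu_\iota$. As in~\cite{DJ}, the points whose future or past avoids $\Omega$ form porous sets. Here these sets lie exactly on the two sides of a finite Fourier transform.

\begin{prop}\label{prop:lift}
For every non-empty open $\Omega\subset Z$ there is $c>0$ such that $\mu_\iota(\Omega)\ge c$ for all embeddings $\iota$ with $N$ sufficiently large.
\end{prop}

\begin{proof}
Shrinking $\Omega$, we may assume that it is $K(m)$-invariant. The set $\Omega\,a(\Z_p^\times)$ is a union of at most $p^m$ translates of $\Omega$, all with the same $\mu_\iota$-measure. So we may also assume that $\Omega$ is invariant under $a(\Z_p^\times)$.

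A lattice acts minimally on $\PP^1(\Q_p)$. Equivalently, each orbit in $Z$ of the upper or the lower triangular group is dense. By compactness, finitely many elements $u(y)a(p^\tau)$ suffice to move every point of $Z$ into $\Omega$, and the same holds for the elements $\bar u(y)a(p^{-\tau})$. Apply this to the points $za(p^{C_0})$ and $za(p^{-C_0})$, with $C_0$ large. We obtain an integer $C$ such that, for every $z$, there are $y,y'\in\Z_p$ and $0\le\tau,\tau'\le C$ with
\begin{equation}\label{eq:hit}
zu(y)a(p^\tau)\in\Omega,\qquad z\bar u(y')a(p^{-\tau'})\in\Omega.
\end{equation}
Put $L=C+2m$. Choose $s\ge L$ so large that the bound in Theorem~\ref{thm:fup} is at most $1/2$, and assume that $N\ge2s+4m$.

Write $r=N_1$ and $\beta=p^{-r-s}/\Lambda$. For $x,\xi\in\Z_p/p^s\Z_p$, consider the unit vectors
$$
\delta_x=\pi(u(p^rx))v_{r+s},\qquad\epsilon_\xi=\pi(\bar u(\beta\xi))v_r .
$$
By \eqref{eq:action}, we have $\epsilon_\xi=p^{-s/2}\sum_xe(x\xi/p^s)\delta_x$. For $z\in Z$, set $F_z(x)=(\iota\delta_x)(z)$. Then $(\mathcal F_s^{-1}F_z)(\xi)=(\iota\epsilon_\xi)(z)$, and $\int\|F_z\|^2\,dz=p^s$. Define
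\begin{align*}
X_z&=\{x:\ za(p^r)\,u(x)\,a(p^\tau)\notin\Omega\ \text{ for all }0\le\tau\le s-2m\},\\
Y_z&=\{\xi:\ za(1/\beta)\,\bar u(\xi)\,a(p^{-\tau})\notin\Omega\ \text{ for all }0\le\tau\le s-2m\}.
\end{align*}
These are well defined modulo $p^s$, because $\Omega$ is $K(m)$-invariant.

Both sets are $L$-porous. Indeed, given a class $x_0$ modulo $p^j$ with $j\le s-L$, apply \eqref{eq:hit} to the point $za(p^r)u(x_0)a(p^j)$. This gives
$$
za(p^r)\,u(x_0+p^jy)\,a(p^{j+\tau})\in\Omega,\qquad j+\tau\le s-2m.
$$
Since $L-\tau\ge m$, the whole class of $x_0+p^jy$ modulo $p^{j+L}$ misses $X_z$. The argument for $Y_z$ is the same, with $\bar u$ and $a(p^{-j})$.

Two orthogonal projections satisfy $\|P+Q\|\le1+\|PQ\|$, and $\mathcal F_s^{-1}$ is the complex conjugate of $\mathcal F_s$. So Theorem~\ref{thm:fup} gives
\begin{equation}\label{eq:twosums}
\tfrac12\|F_z\|^2\le\sum_{x\notin X_z}|\iota\delta_x(z)|^2+\sum_{\xi\notin Y_z}|\iota\epsilon_\xi(z)|^2.
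\end{equation}
We have $a(p^r)u(x)=u(p^rx)a(p^r)$ and $a(1/\beta)\bar u(\xi)=\bar u(\beta\xi)a(1/\beta)$. For fixed $x$, $\xi$ and $\tau$, a change of variables and \eqref{eq:action} therefore give
\begin{align*}
\int_Z\one_\Omega\big(za(p^r)u(x)a(p^\tau)\big)\,|\iota\delta_x(z)|^2\,dz&=\int_\Omega|\iota v_{s-\tau}|^2\,dz,\\
\int_Z\one_\Omega\big(za(1/\beta)\bar u(\xi)a(p^{-\tau})\big)\,|\iota\epsilon_\xi(z)|^2\,dz&=\int_\Omega|\iota v_{N-s+\tau}|^2\,dz.
\end{align*}
Both indices lie in $[m,N-2m]$, so both integrals equal $\mu_\iota(\Omega)$ by \eqref{eq:indep}. There are at most $s$ values of $\tau$. Integrating \eqref{eq:twosums} over $Z$, we find $\frac12p^s\le2sp^s\mu_\iota(\Omega)$, that is, $\mu_\iota(\Omega)\ge1/(4s)$.
\end{proof}

To prove Theorem~\ref{thm:mass}, we may assume that $\Omega$ is compact and open. Apply Proposition~\ref{prop:all} with $f=\one_\Omega$ and $\varepsilon=\frac12\int f\,dz$. Each of the finitely many functions $g^{-1}f$, $g\in\Sigma$, is the indicator function of a non-empty open set, so Proposition~\ref{prop:lift} bounds $\mu_\iota(g^{-1}f)$ from below.\qed

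\section{Proof of Theorem \ref{thm:scar}}

Let $\fo$ be the ring of integers of $F$, let $U\subset F^\times$ be the group of elements of norm one, and let $|\cdot|$ extend the absolute value of $\Q_p$. The principal series $\pi=\pi_\chi$ acts on $L^2(F)$ by \eqref{eq:model}, with $|g'(x)|$ in place of $|g'(x)|^{1/2}$. Write $K_F(m)$ for the principal congruence subgroups of $\PGL_2(\fo)$.

Take $\chi$ trivial on $\Q_p^\times$, with $N=N(\chi)\ge2$. Such characters exist with $N$ arbitrarily large. Since $\chi(y/\bar y)=\chi^2(y)$, the character $\chi$ is non-trivial on $U\cap(1+p^{N-1}\fo)$. Put $N_2=N-N_1$ and $v=\one_{p^{N_1}\fo}$.

The functional $\ell(f)=\int_{\Q_p}f(x)\,dx$ converges on smooth vectors. It is $G$-invariant by the change of variables formula on $\Q_p$. Let $\Phi(g)=\ell(\pi(g)v)$.

\begin{lem}\label{lem:support}
The function $\Phi$ is supported in $G\,a(\fo^\times)K_F(N_2)$.
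\end{lem}

\begin{proof}
Suppose that $\Phi(g)\ne0$. The set $\mathcal S=g^{-1}\PP^1(\Q_p)$ then contains a point $x_0$ with $|x_0|\le p^{-N_1}$. We claim that it also contains a point $x_1$ with $|x_1|\ge p^{N_2}$, where we allow $x_1=\infty$.

If $\infty\notin\mathcal S$, put $\theta=g\infty\in F\setminus\Q_p$. For some $c\in F$ and $\rho\in F^\times$ we have
$$
g^{-1}x=c+\rho\,\omega,\qquad\omega=\frac{x-\bar\theta}{x-\theta},\qquad\frac{d\omega}{dx}=\frac{(\bar\theta-\theta)\,\omega}{(x-\theta)(x-\bar\theta)}.
$$
The last denominator lies in $\Q_p^\times$ when $x\in\Q_p$. The map $x\mapsto\omega$ identifies $\PP^1(\Q_p)$ with $U$, and takes $|d\omega/dx|\,dx$ to a Haar measure. So $\Phi(g)$ is a multiple of
$$
\int_U\chi(\omega)\,v(c+\rho\omega)\,d\omega .
$$
The integrand is supported on a coset of $\{\omega\in U:|\omega-1|\le p^{-N_1}/|\rho|\}$. The integral vanishes unless $\chi$ is trivial on this subgroup, which forces $|\rho|\ge p^{N_2}$. Every point of $U$ is at distance one from some other point of $U$. Hence $\mathcal S=c+\rho U$ contains a point at distance $|\rho|$ from $x_0$, and the claim follows.

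The element $k=\left(\begin{smallmatrix}1&x_0\\1/x_1&1\end{smallmatrix}\right)$ lies in $K_F(N_2)$, and $gk$ maps both $0$ and $\infty$ into $\PP^1(\Q_p)$. Since $G$ is doubly transitive on $\PP^1(\Q_p)$, we conclude that $gk\in G\,a(F^\times)=G\,a(\fo^\times)$.
\end{proof}

Let $\Gamma_0=\Gamma\cap G$. By the lemma, $\Phi$ has compact support modulo $\Gamma_0$. The translates of $v$ span the smooth vectors. So, for every smooth vector $f$, the series
$$
(\iota f)(\Gamma g)=\sum_{\gamma\in\Gamma_0\backslash\Gamma}\ell(\pi(\gamma g)f)
$$
is locally finite, and $\iota$ is an intertwining map. Let $S$ be the image of $G\,a(\fo^\times)$ in $\Gamma\backslash\PGL_2(F)$. It is compact, and it is null because $G\,a(\fo^\times)$ has dimension at most five, while $\PGL_2(F)$ has dimension six over $\Q_p$. The function $\iota v$ is supported in $SK_F(N_2)$, and these sets shrink to $S$ as $N\to\infty$.

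It remains to show that $\iota v\ne0$ for large $N$. An element $\gamma\notin G$ maps at most two points of $\PP^1(\Q_p)$ into $\PP^1(\Q_p)$. As $\Gamma$ is countable, we can fix $g_0\in G$ such that $\gamma g_0(0)\notin\PP^1(\Q_p)$ for all $\gamma\in\Gamma\setminus\Gamma_0$. For these $\gamma$, the element $\gamma g_0$ is outside the closed set $G\,a(\fo^\times)$. Only finitely many cosets $\Gamma_0\gamma$ satisfy $\gamma g_0\in G\,a(\fo^\times)K_F(1)$. So, for large $N$, only the trivial coset contributes at $g_0$, and
$$
(\iota v)(\Gamma g_0)=\Phi(g_0)=\ell(v)>0 .
$$
The normalized functions $\iota v$, for a sequence of characters with $N\to\infty$, have the required properties.\qed

\end{document}
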